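\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\vv}{{\bf v}}
\newcommand{\sfb}{{\sf b}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\begin{document}
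\title{Global Nonlinear Stability of Minkowski Space in Quadratic Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fourth-order field equations of quadratic gravity form a coupled system of wave and Klein-Gordon equations in three space dimensions, in which the massive field of spin two is a ghost: it carries negative energy. We prove that Minkowski space is nevertheless nonlinearly stable, for all positive values of the two masses. Small data which are stationary and Ricci-flat outside a ball have a global, causally geodesically complete development, whose Ricci curvature decays like $t^{-3/2}$. As a consequence, the theory has complete, regular solutions of negative mass. The usual energy estimates for this system lose either a derivative or a power of $t$. We recover the loss from the oscillation of the massive fields.
\end{abstract}

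\section{Introduction}
This paper concerns the Cauchy problem for Lorentzian metrics $g$ on $\R^{1+3}$, of signature $(-,+,+,+)$, which are critical points of the action
$$
\int\Bigl(R+\frac{1}{6m_0^2}R^2-\frac{1}{2m_2^2}W_{abcd}W^{abcd}\Bigr)\,d{\rm vol}_g .
$$
Here $R$ is the scalar curvature, $W$ is the Weyl tensor, and $m_0,m_2>0$. Writing $G_{ab}$ for the Einstein tensor and $\Box_g=\nabla^a\nabla_a$, the field equations are
\begin{equation}\label{Eq}
E_{ab}:=G_{ab}+\frac{1}{3m_0^2}\Bigl(g_{ab}\Box_gR-\nabla_a\nabla_bR+RR_{ab}-\frac14R^2g_{ab}\Bigr)-\frac{1}{m_2^2}B_{ab}=0,
\end{equation}
where
\begin{align*}
B_{ab}={}&\Box_gR_{ab}-\tfrac16g_{ab}\Box_gR-\tfrac13\nabla_a\nabla_bR\\
&+2R_{acbd}R^{cd}-\tfrac23RR_{ab}-\tfrac12g_{ab}\bigl(R_{cd}R^{cd}-\tfrac13R^2\bigr).
\end{align*}
The tensor $E$ is divergence free for every metric. Up to the Gauss-Bonnet term, this is the general parity invariant correction to Einstein's action which is quadratic in the curvature. Stelle \cite{Ste77,Ste78} showed that the theory is renormalizable, and that its linearization at the Minkowski metric $\eta$ describes a massless graviton, a scalar of mass $m_0$, and a field of spin two and mass $m_2$. If $m_0^2$ or $m_2^2$ were negative, the linearized equations would have exponentially growing solutions.

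The last field has negative energy. This is an instance of Ostrogradsky's theorem, and it is often taken to mean that the vacuum is unstable, since positive and negative energy can be created together at no cost (see \cite{Woo15}). Stable mechanical systems with ghosts are known \cite{DMV22}, and the numerical evolutions of \eqref{Eq} in \cite{HL23} suggest that stable regimes exist. Local well-posedness was proved by Noakes \cite{Noa83}. We know of no proof that small solutions of \eqref{Eq} are global once the ghost is excited.

From the analytic point of view, \eqref{Eq} is a system of wave and Klein-Gordon equations. Let us recall what is known for such systems in three space dimensions. Small solutions of quadratic Klein-Gordon equations are global by Klainerman \cite{Kla85} and Shatah \cite{Sha85}. Coupled systems were treated by Georgiev \cite{Geo90} under the strong null condition. Katayama \cite{Kat12} replaced it by the null condition on the wave self-interactions, together with a restriction on undifferentiated wave components. The Einstein equations satisfy neither hypothesis, but their weak null structure is enough for stability (Lindblad-Rodnianski \cite{LR05}). Stability in the presence of a massive scalar field is due to LeFloch-Ma \cite{LM16}, Wang \cite{Wan20} and Ionescu-Pausader \cite{IP22}. Further results cover $f(R)$ gravity \cite{LM17}, which includes the case $m_2=\infty$ of \eqref{Eq}, the Kaluza-Klein spacetime \cite{HSW}, and massive Dirac fields \cite{LMZ}.

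The term $W^2$ brings in a difficulty of a different kind. With $h=g-\eta$, $v$ standing for the Ricci curvature, and $\Box=-\pa_t^2+\Delta$, the equations have the schematic form
$$
\Box h=v+\cdots,\qquad (\Box-m^2)v=v\,\pa^2h+\cdots .
$$
The unknown $w=h-v/m^2$ removes the linear source. However, both equations then contain $v\,\pa^2w$ and $v\,\pa^2v$ with non-symmetric coefficients, and the energy estimate loses a derivative. If we keep $h$, no derivative is lost, but the linear source costs a factor $t$. Heuristically, the amplitude $y$ of a high frequency wave obeys $y''=c\,v\,y$ along a light ray. Even the sharp bound $|v|\lesssim\ve t^{-3/2}$ is compatible with growth like $\exp(C\sqrt\ve\,t^{1/4})$. Thus decay alone does not close the argument, and we must use the fact that $v$ oscillates along light rays.

Our purpose is to prove that Minkowski space is stable for \eqref{Eq}, with no restriction on $m_0,m_2>0$ and no symmetry assumption. As in \cite{LR05} and \cite{LM16}, the data are taken to be an exact stationary solution outside a ball. We do not treat general asymptotically flat data.

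\section{The Main Result and Examples}
We write $r=|x|$ and $L=\pa_t+\pa_r$, and we place the initial slice at $t=3$.

\begin{definition}\label{Adm}
Let $N_0$ be a positive integer. A smooth Lorentzian metric $g_0$, defined near $\{t=3\}$, is {\it admissible of size $\ve$} if the following conditions hold.
\begin{enumerate}
\item[(a)] $E(g_0)$ vanishes to infinite order on $\{t=3\}$.
\item[(b)] $|\pa^\alpha(g_0-\eta)|\le\ve$ for $t=3$, $r\le1$ and $|\alpha|\le N_0$.
\item[(c)] For $r\ge1$, $g_0$ coincides with a Ricci-flat metric $\eta+h^{\rm st}(x)$ which is independent of $t$ and defined for $r\ge1/2$. Moreover, for some $M$ with $|M|\le\ve$ and all $|\alpha|\le N_0$,
$$
|\pa^\alpha h^{\rm st}|\le\ve r^{-1-|\alpha|},\qquad \bigl|\pa^\alpha\bigl(h^{\rm st}(L,L)-4M/r\bigr)\bigr|\le\ve r^{-2-|\alpha|}.
$$
\end{enumerate}
\end{definition}
Only the Taylor series of $g_0$ along $t=3$ matters. Condition (a) is a convenient way to impose the four constraint equations on the time derivatives of order at most three; the other equations determine the higher ones (see Example~\ref{Neg}).

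\begin{theorem}\label{Main}
Let $m_0,m_2>0$. There are an integer $N_0$ and positive constants $\ve_0$ and $C$ with the following property. If $g_0$ is admissible of size $\ve\le\ve_0$, then \eqref{Eq} has a smooth solution $g$ on $[3,\infty)\times\R^3$ whose Taylor series along $\{t=3\}$ is that of $g_0$, up to a change of coordinates fixing this slice. The slices of constant $t$ are Cauchy hypersurfaces, $g$ is future causally geodesically complete, and its components satisfy
\begin{equation}\label{Decay}
|g-\eta|\le C\ve\,\frac{\log t}{t},\qquad |\Riem|\le\frac{C\ve}{t},\qquad |\Ric|\le\frac{C\ve}{t^{3/2}}\Bigl(1-\frac rt\Bigr)_+^4 .
\end{equation}
\end{theorem}

The sign of the mass $M$ is arbitrary. The {\it a priori} estimate behind the theorem (Proposition~\ref{Boot}) holds for a larger class: the Einstein equations coupled, possibly linearly, to finitely many massive tensor fields which interact with the full curvature tensor.

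The proof takes place on the hyperboloids $t^2-r^2=s^2$. The differential equation along rays for the massive fields goes back to \cite{Kla85}, and we use it in the manner of \cite{LM16}. The treatment of the Einstein nonlinearity follows \cite{LR05}. Letting a higher energy grow like $s^{1/2}$ is an idea from \cite{LM16} and \cite{HSW}.

Two further ingredients deal with the term $v\,\pa^2h$. First, we use a ladder of energies, each with one more translation than the previous one and an extra growth $s^{1/2}$. On every rung but the last, the loss of a derivative is then harmless. Second, on the last rung the permitted growth is so large that the multiplier need not be a Killing field. We choose it parallel to the direction in which $v$ oscillates. The dangerous trilinear term then becomes a divergence, up to acceptable errors. This is a normal form carried out in the energy, in the spirit of \cite{Sha85} and \cite{HITW}.

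\begin{example}[Schwarzschild and Kerr exteriors]
Condition (c) holds for the Schwarzschild metric of small mass, of either sign, in isotropic, harmonic or standard coordinates. It also holds for the Kerr metric with small mass and $|a|\le1/4$, in the Cartesian coordinates associated with the Boyer-Lindquist ones. In these cases (c) is preserved by time reflection, so the solution is also global and complete to the past.
\end{example}

\begin{example}[Einstein-Weyl gravity]
The equation $G_{ab}=m_2^{-2}B_{ab}$ is equivalent to \eqref{Eq} together with $R=0$. By \eqref{Tr} below, the condition $R=0$ is propagated by \eqref{Eq}. Hence Theorem~\ref{Main} covers this theory as well.
\end{example}

\begin{example}[Solutions of negative mass]\label{Neg}
Let $q_0\ne0$ be a smooth, even, trace-free symmetric tensor on $\R^3$, supported in $r\le1/2$, with $\pa_i\pa_jq_0^{ij}=0$. For instance, take $q_0^{11}=-q_0^{22}=\pa_1\pa_2\varphi$ and $2q_0^{12}=(\pa_2^2-\pa_1^2)\varphi$ with $\varphi$ even. We claim that for small $\lambda$ there are time symmetric admissible data of size $O(\lambda)$, with Schwarzschild exterior of mass
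\begin{equation}\label{NegM}
M=-\frac{\lambda^2}{16\pi m_2^2}\int|q_0|^2dx+O(\lambda^3).
\end{equation}
By Theorem~\ref{Main} and reflection, {\it \eqref{Eq} has smooth, asymptotically flat, causally geodesically complete solutions on $\R^4$ with negative ADM mass.}

To see this, we seek $g_0=-dt^2+\gamma(t)$ as a power series in $(t-3)^2$. Its first term is $\gamma=(1+M\chi_1/2r)^4dx^2$, where $\chi_1(r)=0$ for $r\le1/4$ and $\chi_1(r)=1$ for $r\ge1/2$. Prescribing the next term is equivalent to prescribing $q=(G_{ij})$ at $t=3$, or
$$
\varpi=m_2^{-2}\bigl(q-\tfrac13(\tr q)\gamma\bigr)+\tfrac13m_0^{-2}(\tr q)\gamma .
$$
The terms of $E_{ij}$ with four time derivatives are those of $\pa_t^2\varpi_{ij}$, so $E_{ij}=0$ determines the rest of the series. Since $\dv E=0$ and $E_{0i}$ is odd in $t-3$, condition (a) reduces to $E_{00}=0$ at $t=3$. There the Bianchi identity gives
$$
E_{00}=\nabla^i\nabla^j\varpi_{ij}+\tfrac12R_\gamma+c\,\Delta_\gamma R_\gamma+{\sf Q}(q,\Ric_\gamma),
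$$
where $c$ is a constant and ${\sf Q}$ is a quadratic form vanishing when $q=0$ and $R_\gamma=0$. For the homogeneous metric $\gamma(t)=dx^2+(t-3)^2q$ with $\tr q=0$, we have at $t=3$
$$
B_{00}=-\pa_t^2G_{00}+2R_{0i0j}R^{ij}+\tfrac12|q|^2=\bigl(1-2+\tfrac12\bigr)|q|^2 .
$$
Hence ${\sf Q}(q,0)=|q|^2/(2m_2^2)$ for trace-free $q$.

Let $\cal O$ be the ball $r<3/4$. Applying Bogovskii's right inverse of the divergence \cite{CM10} twice and symmetrizing, we obtain an operator $\cal B$, bounded from $H_0^k({\cal O})$ to $H_0^{k+2}({\cal O})$ for all $k$ and preserving parity, with $\pa_i\pa_j({\cal B}y)^{ij}=y$ for even $y$ of mean zero (compare \cite{MOT}). Put $\varpi=\lambda m_2^{-2}q_0+{\cal B}y$. The derivative of $(y,M)\mapsto E_{00}$ at the origin is invertible, because $\int R_\gamma\,dx=16\pi M+O(M^2)$. The implicit function theorem gives a solution $(y,M)=O(\lambda^2)$. The equation expresses $y$ by $\varpi$ and $\pa\varpi$, so $y$ is smooth. Integrating the equation yields \eqref{NegM}. For $r\ge3/4$ the series is that of the Schwarzschild metric in Gaussian coordinates. A change of coordinates and Borel's lemma now give (a)--(c).
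\end{example}

\section{Preliminary Results}
We set $u=t-r$, $s=\sqrt{t^2-r^2}$, and
$$
\cD_S=\{t\ge3,\ u\ge1,\ s\le S\},\qquad \cH_\sigma=\{s=\sigma,\ u\ge1\}\quad(\sigma\ge3).
$$
On $\cD_S$ we have $s\le t\le s^2$ and $ut\le s^2\le2ut$. The norm of $L^2(\cH_s,dx)$ is written $\|\cdot\|$, and $dx\,dt=(s/t)\,dx\,ds$. Unless $g$ is mentioned, indices are moved with $\eta$.

Let $\Omega^\beta$ be a product of $|\beta|$ Lie derivatives along the Lorentz fields $\Omega_{ab}=x_a\pa_b-x_b\pa_a$, and put $|\Omega^{\le i}\phi|=\sum_{|\beta|\le i}|\Omega^\beta\phi|$. For $I=(\alpha,\beta)$ we define
$$
Z^I=\pa^\alpha\Omega^\beta,\qquad |I|=|\alpha|+2|\beta| .
$$
We call $|I|$ the {\it order} and $|\beta|$ the {\it level} of $Z^I$. The Leibniz rule holds for $Z^I$ and Lorentz covariant products.

Let $\pa_s=s^{-1}x^a\pa_a$ and $s_a=\pa_as=O(t/s)$. We have $\Box=-\pa_s^2-3s^{-1}\pa_s+s^{-2}\Delta_H$, where $\Delta_H$ is a quadratic polynomial in the fields $\Omega_{ab}$. The identity $\pa_a=s_a\pa_s-s^{-2}x^b\Omega_{ba}$ gives
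\begin{equation}\label{Ray}
\begin{aligned}
\pa_a\phi&=s_a\pa_s\phi+O\bigl(ts^{-2}|\Omega^{\le1}\phi|\bigr),\\
\pa_a\pa_b\phi&=s_as_b\pa_s^2\phi+O\bigl(t^3s^{-4}|\pa\Omega^{\le1}\phi|\bigr).
\end{aligned}
\end{equation}
Expressing $\pa_i$ by $\pa_t$ and the boosts, we also get
\begin{equation}\label{Ell}
|\Box\phi|\lesssim\frac ut|\pa^2\phi|+\frac1t|\pa\Omega^{\le1}\phi|,\qquad
|\pa^2\phi|\lesssim\frac tu|\Box\phi|+\frac1u|\pa\Omega^{\le1}\phi| .
\end{equation}
If $\phi$ vanishes near $u=1$, then
\begin{equation}\label{Sob}
\frac{d}{ds}\|\phi\|\le\|(s/t)\pa_t\phi\|,\qquad t^{3/2}|\phi|\lesssim\|\Omega^{\le2}\phi\| .
\end{equation}
The first inequality follows by differentiating at fixed $x$. The second is \cite[Lemma 7.6.1]{Hor97}.

We now reduce the order of \eqref{Eq}. The symbol $*$ denotes a linear combination of contractions with $g$. Let $\mu=m_2^2/m_0^2$ and ${\sf D}=\frac13\nabla^2+\frac16m_0^2g$. For every metric,
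\begin{align}
\tr_gE&=m_0^{-2}(\Box_g-m_0^2)R,\label{Tr}\\
-m_2^2E&=(\Box_g-m_2^2)\Ric-(1-\mu){\sf D}R-\tfrac{1+2\mu}{6}\,g\,(\Box_g-m_0^2)R+\Riem*\Ric .\label{Id}
\end{align}

\begin{lemma}\label{Red}
If $E(g)=0$, then $v_0=m_0^{-2}{\sf D}R$ and $v_2=\Ric-v_0$ satisfy
$$
\Ric=v_0+v_2,\qquad(\Box_g-m_j^2)v_j=\Riem*v+\nabla v*\nabla v\quad(j=0,2),
$$
where $v=(v_0,v_2)$.
\end{lemma}
\begin{proof}
By \eqref{Tr}, $\tr_gv_0=R$. Thus $R$ and $\nabla^2R$ are linear in $v$, while $\nabla R$ and $\nabla\Ric$ are linear in $\nabla v$. The contracted Bianchi identity gives $[\Box_g,\nabla^2]R=\Riem*\nabla^2R+\nabla\Ric*\nabla R$, which proves the equation for $v_0$. Since $(m_0^2-m_2^2)v_0=(1-\mu){\sf D}R$, the equation for $v_2$ follows from \eqref{Id}.
\end{proof}

More generally, we allow any system of the form
\begin{equation}\label{Sys}
\Ric=\Lambda v+T(g,v),\qquad(\Box_g-\cM)v=\Riem*v+F(g,v,\nabla v).
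\end{equation}
Here $v$ is a finite family of tensor fields, and $\cM$ acts on each of them as a positive constant. The term $\Lambda v$ is a constant linear combination of those fields which are symmetric $2$-tensors. The functions $T$ and $F$ are smooth and covariant, and vanish to second order in $(v,\nabla v)$.

Next we fix the gauge. To straighten the light cones (compare \cite{Lin17}), we pull back $g_0$ and $\eta+h^{\rm st}$ by $t\mapsto t+2M\log(t/3)$. Let $g^e=\eta+h^e$ be the resulting exterior metric. For $t/4\le r\le t$, the functions $h^e$ and $h^e(L,L)-4Mu/(rt)$ are symbols in $(t,x)$ of size $O(\ve)$, of orders $-1$ and $-2$ respectively. Take a smooth $\chi$ with $\chi=0$ on $[0,1/4]$ and $\chi=1$ on $[1/3,\infty)$. With $V^a(g)=g^{bc}\Gamma^a_{bc}$, we put
$$
w^0=\chi(r/t)h^e,\qquad f=\chi(r/t)V(g^e),
$$
and we impose the gauge condition $V(g)=f$. For $u\ge1$ and $|I|\le N_0-2$,
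\begin{equation}\label{Ext}
\begin{gathered}
|Z^Iw^0|+t|\pa Z^Iw^0|+t^2|\pa^2Z^Iw^0|+t|Z^If|+t^2|\pa Z^If|\lesssim\ve t^{-1},\\
|(Z^Iw^0)(L,L)|\lesssim\ve ut^{-2}.
\end{gathered}
\end{equation}
The last bound needs a comment only when $Z^I=\Omega^\beta$. In that case, use that $\Omega_{ab}$ commutes with $x^a\pa_a=rL+u\pa_t$, and that $|\Omega^\beta u|\lesssim u$.

\begin{lemma}\label{Local}
Let $g_0$ be admissible of small size $\ve$. After a change of coordinates, $E(g)=0$, $V(g)=f$ has a smooth solution for $3\le t\le10$ with the Taylor series of $g_0$. Its derivatives up to any prescribed order differ from those of $\eta$ by $O(\ve)$ if $N_0$ is large. Any continuation equals $g^e$ for $u\le3/2$. If the solution exists on $\cD_S$ for all $S<S_*$, with bounded derivatives up to order $8$ and uniformly spacelike hyperboloids, then it extends beyond $S_*$.
\end{lemma}
\begin{proof}
We solve $\Box_{g_0}x'^a=-f^a(x')$ as a power series with $x'=x+O((t-3)^2)$. For $r\ge1$ the solution is $x'=x$. We may therefore assume that $Y=V(g_0)-f$ vanishes to infinite order at $t=3$.

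Following \cite{Noa83}, consider unknowns $(g,\zeta,\Xi)$, put $Y=V(g)-f$, and solve
\begin{gather*}
\Ric-\tfrac12\cL_Yg=\Xi,\qquad(\Box_g-m_0^2)\zeta=0,\\
(\Box_g-m_2^2)\Xi-(1-\mu){\sf D}\zeta+\Riem*\,\Xi=0,
\end{gather*}
with the product $*$ of \eqref{Id} and the Cauchy data of $(g_0,R(g_0),\Ric(g_0))$. If $\pa g$ and $\pa\zeta$ are adjoined as unknowns, this takes the form $g^{ab}\pa_a\pa_b\Psi={\cal F}(t,x,\Psi,\pa\Psi)$. The classical theory \cite[Chapter 6]{Hor97} gives local existence, continuation, and uniqueness in domains of dependence. The hypersurface $u=\frac32+\frac3{2t}$ is spacelike for $g^e$ by \eqref{Ext}, since its conormal has Minkowski square at most $-3t^{-2}$. It starts at $t=3$, $r=1$. Hence the solution is $(g^e,0,0)$ for $u\le3/2$.

It remains to show that $Y$ and $\tau=\tr_g\Xi-\zeta$ vanish. Both vanish to infinite order at $t=3$. Let $\varrho=R-\zeta=\dv Y+\tau$. Subtracting the equations from \eqref{Id}, we get
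$$
-m_2^2E=\tfrac12\Box_g\cL_Yg-\tfrac{1-\mu}3\nabla^2\varrho-\tfrac{1+2\mu}6\,g\,\Box_g\varrho+O(\nabla Y,\tau),
$$
where $O(\cdot)$ is a linear expression with smooth coefficients. Taking the trace and using \eqref{Tr}, we find $\Box_g\tau=O(\nabla Y,\tau)$. Taking the divergence, we find $\Box_g(\Box_gY-\nabla\tau)=O(\nabla^{\le2}Y,\nabla^{\le1}\tau)$. Thus $(Y,\nabla Y,\Box_gY,\tau)$ solves a homogeneous linear system of wave equations, and vanishes. Then $\Xi=\Ric$, $\zeta=R$ and $E=0$.
\end{proof}

Let $H=g^{-1}-\eta^{-1}$ and $\cP=g^{ab}\pa_a\pa_b$. In our gauge, \eqref{Sys} reads
\begin{align}
\cP h&=-2\Lambda v+Q(\pa h,\pa h)+{\cal R}_0+\cL_fg,\label{Eqh}\\
(\cP-\cM)v&=K(\pa h,\pa v)+\cC_1(h)(v,\pa^2h)+{\cal R}_1 .\label{Eqv}
\end{align}
The terms have the following structure.
\begin{itemize}
\item $Q$ is a symmetric bilinear form, a combination of contractions with $\eta$.
\item $K(\pa h,\pa v)=\eta^{ab}\omega_a\pa_bv$, where the entries of the matrix $\omega_a$ are linear in the quantities $\pa_ah_{bc}+\pa_bh_{ac}-\pa_ch_{ab}$.
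\item $\cC_1(h)$ is bilinear and smooth in $h$.
\item ${\cal R}_0$ is a sum of products $h\,\pa h\,\pa h$ and $vv$, with coefficients smooth in $(h,v)$.
\item With $\vv=(v,\pa v)$, ${\cal R}_1$ is a sum of products $\vv\vv$, $f\vv$, $h\,\pa h\,\pa v$ and $v\,\pa h\,\pa h$, with coefficients smooth in $(h,\pa h,\vv)$.
\end{itemize}
We remove the linear source by setting
$$
w=h+2\Lambda\cM^{-1}v,\qquad U=(w,v),
$$
and we extend $\cM$ by zero on $w$. Then
\begin{equation}\label{Eqw}
\cP w=Q(\pa h,\pa h)+{\cal R}_0+\cL_fg+2\Lambda\cM^{-1}\bigl(K(\pa h,\pa v)+\cC_1(h)(v,\pa^2h)+{\cal R}_1\bigr).
\end{equation}
We write $\cC(h)(v,\pa^2h)$ for the terms containing $\cC_1$ in the system \eqref{Eqw}, \eqref{Eqv} for $U$. The functions $h^1=h-w^0$, $w^1=w-w^0$ and $U^1=(w^1,v)$ vanish for $u\le3/2$.

We close this section with two elementary lemmas. The first is an estimate of John's type \cite{Joh79}.

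\begin{lemma}\label{John}
Let $\phi$ be smooth on $\cD_S$, vanish for $u\le3/2$, and have Cauchy data of size $O(a_0)$ in $C^2$ at $t=3$. If $\nu\ge0$ and $|\Box\phi|\le a_0t^\nu(t^{-9/4}u^{-3/4}+t^{-2}u^{-3/2})$, then $|\phi|\lesssim a_0t^{-1+\nu}\log(2t/u)$.
\end{lemma}
\begin{proof}
The data contribute $O(a_0/t)$. By positivity of the fundamental solution and the formula for radial sources, the source contributes at most
$$
\frac{Ca_0t^\nu}r\int_u^{t+r}\!\!\int_1^u\bigl(\alpha^{-5/4}\beta^{-3/4}+\alpha^{-1}\beta^{-3/2}\bigr)d\beta\,d\alpha\lesssim\frac{a_0t^\nu}r\log\frac{t+r}{t-r}.\qedhere
$$
\end{proof}

\begin{lemma}\label{Interp}
Let $|\phi|_{(i)}$ be the sum of the norms of all iterated Lie derivatives of $\phi$ along at most $i$ of the fields $\pa_a$, $\Omega_{ab}$. Let $\varrho$ be a product of powers of $t$ and $u$. If $|\phi|\le a_0\varrho$ and $|\phi|_{(n)}\le a_1t^6\varrho$ on $\cD_S$, then for $i\le n$,
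$$
|\phi|_{(i)}\lesssim a_0^{1-i/n}(a_1t^6)^{i/n}\varrho\qquad\text{on }\cD_S\cap\{t\ge4,\ u\ge3/2\}.
$$
\end{lemma}
\begin{proof}
Fix a point $p$ of this set. Consider the maps $\gamma(x)=e^\xi x+b$, where $\xi$ lies in a fixed small ball of the Lorentz algebra and $b$ is small and lies in the past cone. They send $p$ into $\cD_S$ and change $t$ and $u$ by bounded factors. Apply the interpolation inequality between $C^0$ and $C^n$ to the function $(\xi,b)\mapsto(\gamma^*\phi)(p)$ on this fixed convex domain.
\end{proof}

\section{Estimates for the Null Forms}
Let $\ell=du$, so that $\ell^a=-L^a$, and let $\bp_a=\pa_a-\ell_a\pa_t$. For a symmetric tensor $p$ we put
$$
|p|_{LL}=|p(L,L)|,\qquad|p|_\cT=\min_{\lambda\in\R}|p-\lambda\,\ell\otimes\ell|,\qquad D(p)_a=\ell^bp_{ab}-\tfrac12\ell_a\tr p .
$$
Then $|p|_{LL}\lesssim|D(p)|$, and
\begin{equation}\label{Good}
|\bp\phi|\lesssim\frac1t|\Omega^{\le1}\phi|+\frac ut|\pa\phi|,\qquad
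|p^{ab}\pa_a\pa_b\phi|\lesssim|p|_{LL}|\pa^2\phi|+|p||\bp\pa\phi| .
\end{equation}
The gauge condition is $\pa^bh_{ab}-\frac12\pa_a\tr h=f_a+O(h)(\pa h,f)$. Applying $Z^I$ gives
\begin{equation}\label{Gauge}
|D(\pa_tZ^Ih)|\lesssim|\bp Z^Ih|+\bigl|Z^I\bigl(f+O(h)(\pa h,f)\bigr)\bigr| .
\end{equation}
The next lemma is a form of the weak null structure found in \cite{LR05}.

\begin{lemma}\label{Null}
For symmetric $p,p'$, we have
$$
Q(\ell\otimes p,\ell\otimes p')=P(p,p')\,\ell\otimes\ell+O\bigl(|D(p)||p'|+|p||D(p')|\bigr),
$$
with $|P(p,p')|\lesssim|p|_\cT|p'|_\cT$. With $\ell^3=\ell\otimes\ell\otimes\ell$, we also have
\begin{equation}\label{Null3}
|Q(\ell^3,\pa\phi)|\lesssim|\bp\phi|+|D(\pa_t\phi)|,\qquad|K(\ell^3,\pa\phi)|\lesssim|\bp\phi| .
\end{equation}
\end{lemma}
\begin{proof}
Each term of $Q$ is a contraction of $\ell\otimes p\otimes\ell\otimes p'$ with two free indices. Whenever a factor $\ell$ is contracted with $p$, replace $\ell^bp_{ab}$ by $\frac12\ell_a\tr p$, at the cost of $D(p)$. Do the same for $p'$. After at most two steps, either the two factors $\ell$ are contracted with each other and the term vanishes, or they carry the free indices. The coefficient of $\ell\otimes\ell$ is then $c_1\tr p\tr p'+c_2p^{ab}p'_{ab}$. Now split off the multiples of $\ell\otimes\ell$ from $p$ and $p'$. Their contributions are bounded by $|p||p'|_{LL}+|p|_{LL}|p'|$, and we put them in the error.

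Since $D(\ell\otimes\ell)=0$, the first bound in \eqref{Null3} follows by taking $p=\ell\otimes\ell$ and $p'=\pa_t\phi$. For the second, note that $\omega_a$ is a multiple of $\ell_a$, and $\ell^a\pa_a=\ell^a\bp_a$.
\end{proof}

Set
$$
\rho=t^{-3/2}(u/t)^4\approx t^{-3/2}(s/t)^8 .
$$
In the rest of this section $(g,v)$ solves \eqref{Sys} on $\cD_S$ with $V(g)=f$, and equals $(g^e,0)$ for $u\le3/2$. We assume that
\begin{equation}\label{Lossy}
|Z^Iw|+u|\pa Z^Iw|\le\ve_1t^{-1+\delta},\qquad|Z^Iv|\le\ve_1t^\delta\rho\qquad(|I|\le n),
\end{equation}
where $n\ge10$, $\ve\le\ve_1\ll1$ and $0<\delta\le10^{-3}$.

\begin{lemma}\label{Cons}
For $|I|\le n-6$, we have
\begin{gather}
|\bp Z^Iw|\lesssim\ve_1t^{-2+\delta},\qquad u|\pa^2Z^Iw|+t|\bp\pa Z^Iw|\lesssim\ve_1t^{-1+2\delta}u^{-1},\label{C1}\\
|D(\pa_tZ^Ih)|+|D(\pa_tZ^Iw)|+u^{-1}\bigl(|Z^Ih|_{LL}+|Z^IH|_{LL}\bigr)\lesssim\ve_1t^{-3/2+\delta}.\label{C2}
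\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{Good}. Inserting \eqref{Lossy} into \eqref{Eqw} gives $|\Box Z^Iw|\lesssim\ve_1t^{-2+2\delta}u^{-1}$. The rest of \eqref{C1} then follows from \eqref{Ell} and \eqref{Good}. The bounds for $D$ follow from \eqref{Gauge}. For $r\ge t/2$, integrate $(\pa_tZ^Ih)(L,L)$ in $t$ at fixed $x$, starting from $u=1$, where \eqref{Ext} applies. For $r\le t/2$, the bound for $|Z^Ih|_{LL}$ is weaker than \eqref{Lossy}. Finally, $H=-h+O(h^2)$.
\end{proof}

We shall use two energies. For a covector $\xi$, let $|\xi|_s^2=\eta^{ab}\xi_a\xi_b+2\xi(\pa_s)^2$. In a null frame,
\begin{equation}\label{Milne}
|\xi|_s^2\approx(t/s)^2|\xi(L)|^2+|\xi_{\rm ang}|^2+(s/t)^2|\xi(\pa_t-\pa_r)|^2 .
\end{equation}
For a vector valued function $\phi$ and a nonnegative diagonal matrix $\cM$, put
\begin{align*}
e[\phi]^2&=\int_{\cH_s}\bigl((s/t)^2|\pa\phi|^2+|\bp\phi|^2+\cM\phi\cdot\phi\bigr)dx,\\
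\tilde e[\phi]^2&=\int_{\cH_s}\bigl(|d\phi|_s^2+\cM\phi\cdot\phi\bigr)dx .
\end{align*}
We take $\cM=0$ for $w$ and $h$. Note that $e\lesssim\tilde e$. The second energy belongs to the multiplier
$$
X=(t/s)\pa_s=ts^{-2}x^a\pa_a .
$$

\begin{lemma}\label{Energy}
Assume in addition that $\pa h=\lambda\ell^3+O(\ve_1/t)$ for some function $\lambda$. Let $\phi$ vanish for $u\le3/2$, and let $(\cP-\cM)\phi=F$. There is an absolute constant $C_0\ge1$ such that, for small $\ve_1$ and $3\le s\le S$,
\begin{align}
e[\phi](s)&\le C_0\Bigl(e[\phi](3)+\int_3^s\Bigl(\frac{C\ve_1}{s'}e[\phi]+\|F\|\Bigr)ds'\Bigr),\label{En1}\\
\tilde e[\phi](s)^2&\le C_0\Bigl(\tilde e[\phi](3)^2+\int_3^s\tilde e[\phi]^2\frac{ds'}{s'}+\Bigl|\iint_{3\le s'\le s}F\cdot X\phi\,dx\,dt\Bigr|\Bigr).\label{En2}
\end{align}
Moreover, the hyperboloids are uniformly spacelike.
\end{lemma}
\begin{proof}
Let $T^a{}_b=g^{ac}\pa_c\phi\cdot\pa_b\phi-\frac12\delta^a_b(g^{cd}\pa_c\phi\cdot\pa_d\phi+\cM\phi\cdot\phi)$. For any vector field $Y$,
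$$
\pa_a(T^a{}_bY^b)=F\cdot Y\phi+\pa_aH^{ac}\pa_c\phi\cdot Y\phi-\tfrac12(YH^{cd})\pa_c\phi\cdot\pa_d\phi+T^a{}_b\pa_aY^b .
$$
The flux through $\cH_s$ is $-\int n_aT^a{}_bY^bdx$, with $n=(s/t)ds=\ell+O(u/t)$. When $H=0$, it is comparable to $e^2$ for $Y=\pa_t$, and equals $\frac12\tilde e^2$ for $Y=X$.

For $Y=\pa_t$, the part of the flux containing $H$ is bounded by
$$
\bigl(|H|_{LL}+(u/t)|H|\bigr)|\pa\phi|^2+|H||\pa\phi||\bp\phi| .
$$
Since $|H|_{LL}\lesssim\ve_1u/t$ and $|H|\lesssim\ve_1s/t$, this is $O(\ve_1)$ times the energy density. We have $|\lambda|\lesssim\ve_1s^{-3/2+2\delta}$ and $|\pa_aH^{ac}|\lesssim\ve_1/t$. The two bulk terms containing $H$ are therefore bounded by $\ve_1t^{-1}|\pa\phi|^2+|\lambda||L\phi|^2$. After multiplication by $s/t$, this is $O(\ve_1/s)$ times the energy density. This proves \eqref{En1}.

Now let $Y=X$. By \eqref{Milne},
\begin{equation}\label{MilneH}
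|p^{ab}\xi_a\xi'_b|\lesssim\bigl((t/s)^2|p|_{LL}+(t/s)|p|\bigr)|\xi|_s|\xi'|_s .
\end{equation}
For $p=H$ the factor in parentheses is $O(\ve_1)$. Thus the flux is comparable to $\tilde e^2$, and $g^{-1}(ds,ds)=-1+O(\ve_1)$. In the norm $|\cdot|_s$, the tensor $\pa_aX^b$ has size $O(t/s^2)$ with an absolute constant. So the last bulk term, multiplied by $s/t$, is at most $C/s$ times the density. Since $|\pa\phi|+|X\phi|\lesssim(t/s)|d\phi|_s$, the term with $\pa_aH^{ac}$ contributes $O(\ve_1/s)$ times the density.

It remains to bound $(s/t)XH=\pa_sH$. We have $\pa_s=(s/t)\pa_t+(st)^{-1}x^i(x_i\pa_t+t\pa_i)$, and the boost in the radial direction maps $L$ to a multiple of itself. Hence \eqref{C2} and \eqref{Lossy} give
\begin{align*}
|\pa_sh|_{LL}&\lesssim(s/t)|\pa_th|_{LL}+s^{-1}|\Omega^{\le1}h|_{LL}\lesssim\ve_1(s/t)t^{-3/2+\delta},\\
(t/s)|\pa_sh|&\lesssim|\pa h|+ts^{-2}|\Omega^{\le1}h|\lesssim\ve_1s^{-3/2+2\delta}.
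\end{align*}
As $(t/s)|h|\le1$, the factor in \eqref{MilneH} is $O(\ve_1/s)$ for $p=\pa_sH$. This proves \eqref{En2}.
\end{proof}

\section{Proof of Theorem \ref{Main}}
Fix an even integer $J$, large compared with $C_0^2$. Then take a large multiple $N$ of $8$, and set
$$
N_1=\frac N2+J+10,\qquad\delta=\frac{10^{-3}}N,\qquad\theta=\frac{160}N,\qquad\sigma=\delta+6\theta .
$$
We require $\sigma\le10^{-3}$ and $N\ge4J+60$. Finally, $N_0$ is taken large compared with $N$. Implicit constants may depend on these parameters and on the system, but not on $\ve$, $S$, or the constant $A$ below.

The bootstrap assumptions on $\cD_S$, for $|I|\le N_1$ and $|\alpha|\le N_1$, are
\begin{equation}\label{B}
\begin{gathered}
|Z^Iw|+u|\pa Z^Iw|\le\ve_1t^{-1+\delta},\qquad|Z^Iv|\le\ve_1t^\delta\rho,\\
|\pa_t\pa^\alpha w|_\cT\le\ve_1t^{-1}u^{-1/2},\qquad|\pa^\alpha v|\le\ve_1\rho .
\end{gathered}
\end{equation}

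\begin{proposition}\label{Boot}
Let $(g,v)$ be a smooth solution of \eqref{Sys} on $\cD_S$ with $V(g)=f$, equal to $(g^e,0)$ for $u\le3/2$. Suppose that the derivatives of $(h,v)$ up to order $N+J+4$ are $O(\ve)$ for $t\le6$. There is $A_0$ such that for $A\ge A_0$ and $\ve\le\ve_0(A)$, the bounds \eqref{B} with $\ve_1=A\ve$ imply the same bounds with $\ve_1=A\ve/2$. They also imply $|w|\lesssim A\ve t^{-1}\log t$.
\end{proposition}

The proof occupies Steps 1--6. Theorem~\ref{Main} is deduced in Step 7. By \eqref{B} and \eqref{C1}, for $|\alpha|\le N_1-6$ there are functions $\lambda_\alpha$ such that
\begin{equation}\label{Sharp}
\pa\pa^\alpha w=\lambda_\alpha\ell^3+O(\ve_1t^{-1}u^{-1/2}),\qquad|\lambda_\alpha|\lesssim\ve_1t^{-1+\delta}u^{-1}\lesssim\ve_1s^{-2+2\delta}.
\end{equation}
The same holds for $h$, because $\rho\le t^{-1}u^{-1/2}$. In particular, Lemma~\ref{Energy} applies.

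For $0\le k\le N/2$, we define the ladder of energies
\begin{align*}
\cE_k(s)=\ve+\sup_{3\le s'\le s}\Bigl\{&\sum_{|I|\le N}e[Z^Iw^1]+\sum_{j=1}^Js'^{-j/2}\sum_{|I|\le N+j}e[Z^IU^1]\\
&+s'^{-J/2}\sum_{|I|=N+J+1}e[t^{-1}Z^Ih^1]\Bigr\},
\end{align*}
where all $I$ have level at most $k$. We put $\cG_k=\cE_k+s^{2\delta}\cE_{k-1}$, with $\cE_{-1}=0$. In Steps 1--3, all multi-indices have level at most $k$. In particular, an operator of order greater than $N$ contains a translation.

\smallskip
{\it Step 1: Estimates of the Source Terms.}
Let $0\le j\le J$ and $j^*=\max(j,1)$. By \eqref{Sob} and \eqref{Ext}, for $|I|\le N+j$,
\begin{align}
\|(s/t)\pa Z^Iw\|+\|\bp Z^Iw\|+s^{-1}\|Z^Iw\|&\lesssim s^{j/2}\cE_k,\label{H1}\\
\|(s/t)\pa Z^Iv\|+\|\bp Z^Iv\|+\|Z^Iv\|&\lesssim s^{j^*/2}\cE_k .\label{H2}
\end{align}
For $j=0$ we also have $\|\pa Z^Iv\|\lesssim s^{1/2}\cE_k$. For $|I|=N+J+1$,
\begin{equation}\label{H3}
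\|t^{-1}(s/t)\pa Z^Ih\|+\|t^{-1}\bp Z^Ih\|\lesssim s^{J/2}\cE_k .
\end{equation}

When $Z^I$ is distributed over a product, we call a factor of $U$ which receives the largest order the {\it high} factor. The other factors of $U$ are {\it low}, and \eqref{B}, \eqref{Sharp} and Lemma~\ref{Cons} apply to them. If a low factor has positive level, the high factor has level at most $k-1$. A loss $t^\delta\le s^{2\delta}$ in such a low factor is therefore absorbed by $\cG_k$.

In $Z^I(O(h)\pa h)$, a low factor $h$ is $O(t^{-1+\delta})$ and a low factor $\pa h$ is $O(s^{-3/2+2\delta})$. Hence \eqref{Gauge} gives
\begin{equation}\label{H4}
\begin{aligned}
\|D(\pa_tZ^Ih)\|&\lesssim s^{j^*/2}\cE_k&&(|I|\le N+j),\\
\|t^{-1}D(\pa_tZ^Ih)\|&\lesssim s^{J/2}\cE_k&&(|I|=N+J+1).
\end{aligned}
\end{equation}
Apply the first inequality in \eqref{Sob} to $r(Z^Ih^1)(L,L)$, and use $t\le r+s$ and \eqref{Ext}. We obtain
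\begin{equation}\label{H5}
\bigl\|t\,|Z^Ih|_{LL}\bigr\|\lesssim s^{(j+5)/2}\cE_k\qquad(|I|\le N+j).
\end{equation}

Now define $F_I$ and $F_I'$ by
\begin{equation}\label{Comm}
(\cP-\cM)Z^IU^1=\cC(h)(v,\pa^2Z^Ih)+F_I,\qquad\cP Z^Ih^1=-2\Lambda Z^Iv+F'_I .
\end{equation}
We claim that
\begin{align}
\|F_I\|&\lesssim\ve_1s^{j/2-1}\cG_k+\ve s^{-3/2}&&(|I|\le N+j),\label{S1}\\
\|t^{-1}F'_I\|&\lesssim\ve_1s^{J/2-1}\cG_k+\ve s^{-3/2}&&(|I|=N+J+1).\label{S2}
\end{align}
For $j=0$, only the $w$-component of $F_I$ is meant. We also claim that $\cC(h)(v,\pa^2Z^Ih)$ satisfies \eqref{S1} {\it if $j<J$}. This last claim is immediate: $|v|\lesssim\ve_1s^{-3/2}(s/t)$, and $\|(s/t)\pa^2Z^Ih\|\lesssim s^{(j+1)/2}\cE_k$ by the next rung.

The terms of $F_I$ without a factor of $U$ are $O(\ve t^{-3})$, and $\|t^{-3}\|\lesssim s^{-3/2}$. In every other term the high factor has order at most $|I|+1$, counting the derivatives already present in the equation. We insert $H=-h+O(h^2)$ and write each low factor $h$ as $w-2\Lambda\cM^{-1}v$. The terms bilinear in $U$ with constant coefficients then fall into the classes (A)--(D) below.

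(A) {\it The low factor is $v$ or a derivative of $v$.} It is $O(\ve_1s^{-3/2}(s/t))$, with a loss $t^\delta$ only at positive level. If the high factor contains a translation or comes from $v$, then \eqref{H1} and \eqref{H2} give the bound $\ve_1s^{(j^*-3)/2}\cG_k$, which suffices. If it is $\Omega^\beta w$, we get $\ve_1s^{-1/2}\cG_k$. This suffices for $j\ge1$, and such a term does not occur in the equation for $w$.

(B) {\it The terms $(Z^{I_1}h)^{ab}\pa_a\pa_bZ^{I_2}w$ with the first factor high.} By \eqref{Good} and \eqref{C1}, they are bounded by
$$
\ve_1s^{-4+4\delta}\,t\,|Z^{I_1}h|_{LL}+\ve_1s^{-3+4\delta}|Z^{I_1}h| .
$$
By \eqref{H5}, \eqref{H1} and \eqref{H2}, the norm is $O(\ve_1s^{(j-3)/2+4\delta}\cE_k)$.

(C) {\it The terms from $\cC$ with high factor $Z^{I_1}v$ and low factor $\pa^2Z^{I_2}w$.} The low factor is $O(\ve_1s^{-2+2\delta})$, and $\|Z^{I_1}v\|\lesssim s^{j^*/2}\cE_k$.

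(D) {\it The low factor is $\pa Z^{I_1}w$ in $Q$ or $K$, or it is $(Z^{I_1}w)^{ab}$ with $|I_1|\ge1$ in the commutator with $\cP$.} The high factor has the form $\Psi=\pa Z^{I'}U$ with $|I'|\le|I|$. We have $\|(s/t)\Psi\|\lesssim s^{j/2}\cE_k$, except for the $v$-part of $\Psi$ when $j=0$. That part satisfies $\|\Psi\|\lesssim s^{1/2}\cE_k$, and it occurs only in $Q$ and $K$. So it is enough that the low factor be $O(\ve_1/t)$, and in $Q$ and $K$ also $O(\ve_1s^{-3/2})$, with a loss $s^{2\delta}$ allowed at positive level. This covers all low factors of positive level, and the remainder in \eqref{Sharp}. By \eqref{Null3} and $\ell^a\pa_a=\ell^a\bp_a$, the terms containing $\lambda_\alpha$ are bounded by
$$
|\lambda_\alpha|\bigl(|\bp Z^{I'}U|+|D(\pa_tZ^{I'}h)|\bigr).
$$
By \eqref{H1}, \eqref{H2} and \eqref{H4}, the norm is $O(\ve_1s^{-2+2\delta+j^*/2}\cE_k)$.

(E) {\it All other terms} are at least cubic or contain $f$. The coefficient of the high factor is $O(\ve_1t^{-2+2\delta})$. If the high factor contains a translation or comes from $v$, the norm is $O(\ve_1s^{-2+2\delta+j^*/2}\cE_k)$. Suppose it is $\Omega^\beta w$. Then the coefficient contains either $\pa f$, or two factors one of which is $v$ or a differentiated $U$. So it is $O(\ve_1s^{-5/2+4\delta})$, and the norm is $O(\ve_1s^{-3/2+4\delta}\cE_k)$.

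This proves \eqref{S1}. In $t^{-1}F_I'$, a high factor of order at most $N+J+1$ has coefficient $O(\ve_1t^{-2+2\delta})$, thanks to the weight $t^{-1}$. So \eqref{H1} and \eqref{H2} suffice for these terms. A high factor of order $N+J+2$ occurs in cubic terms and in $f\,\pa Z^Ih$, for which \eqref{H3} suffices. It also occurs in $Q(\pa h,\pa Z^Ih)$ and in $\pa h^{ab}\pa_a\pa_bZ^{I'}h$ with $|I'|=|I|-1$. These two are treated as in (D), using \eqref{Sharp} for $h$, \eqref{H3} and \eqref{H4}. This proves \eqref{S2}.

\smallskip
{\it Step 2: The Trilinear Term on the Last Rung.}
Let $|I|=N+J$. We are going to show that
\begin{equation}\label{Tri}
\Bigl|\iint_{3\le s'\le s}\cC(h)(v,\pa^2Z^Ih)\cdot XZ^IU^1\,dx\,dt\Bigr|\lesssim\ve_1s^J\cG_k^2 .
\end{equation}
A direct use of \eqref{H3} would give $s^{J+1/2}$.

Let $\Sigma$ be a component of $Z^IU^1$, and $\Theta$ a component of $\pa Z^Ih$. By Step 1 and \eqref{Comm},
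\begin{equation}\label{Sizes}
\begin{gathered}
\|(s/t)\Theta\|+\|(s/t)\pa\Sigma\|+\|(s/t)\cP\Theta\|\lesssim s^{J/2}\cG_k,\\
\|(s/t)^2\pa\Theta\|\lesssim s^{J/2+1}\cG_k,\qquad\|(s/t)\cP\Sigma\|\lesssim s^{(J-1)/2}\cG_k .
\end{gathered}
\end{equation}
For the last bound, note that $Z^I$ contains a translation, so that $\cM\Sigma$ is controlled by the rung $J-1$. The term with $\cC$ contributes $s^{-3/2}s^{J/2+1}\cG_k$.

Let $\sfb$ denote any function which is $O(\ve_1s^{-3/2}(s/t)^3)$ and vanishes near $u=1$. Call a function {\it negligible} if its integral obeys the bound in \eqref{Tri}. By \eqref{Sizes} and the Cauchy-Schwarz inequality, the products
$$
\sfb\,\Theta\,\pa\Sigma,\qquad\sfb\,\cP\Theta\,\pa\Sigma,\qquad\sfb\,\Theta\,\cP\Sigma,\qquad\sfb\,\pa\Theta\,\cP\Sigma,\qquad s^{-1/2}\sfb\,\pa\Theta\,\pa\Sigma
$$
have norm $O(\ve_1s^{J-1}\cG_k^2)$ in $L^1(\cH_s)$, and so are negligible. The divergence of a vector field of the form $\sfb\,\pa\Theta\,\pa\Sigma$ or $\sfb\,\Theta\,\pa\Sigma$ is also negligible, since the boundary terms are $O(\ve_1s^{J-1/2}\cG_k^2)$.

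Replacing $\cC(h)$ by $\cC(0)$ changes the integrand by $s^{-1/2}\sfb\,\pa\Theta\,\pa\Sigma$. It is therefore enough to show that $\varphi\,\pa_a\Theta\,X\Sigma$ is negligible, where $a$ is fixed and $\varphi$ is a component of $v$, with mass $m$. Put
$$
b=-m^{-2}X\varphi .
$$
By the sharp bound for $\pa^\alpha v$ in \eqref{B}, the functions $b$, $\pa b$, $\pa^2b$, $\varphi X^c$ and $\pa(\varphi X^c)$ are all of type $\sfb$. By \eqref{Eqv} and \eqref{B},
$$
-\pa_s^2\varphi=\Box\varphi+3s^{-1}\pa_s\varphi-s^{-2}\Delta_H\varphi=m^2\varphi+O\bigl(\ve_1s^{-1+2\delta}(t/s)\rho\bigr).
$$
The factor $t/s$ is constant along rays, so $\pa_sb=-m^{-2}(t/s)\pa_s^2\varphi$. Using \eqref{Ray} and $\eta^{cd}s_d=-x^c/s$, we arrive at the key relation
\begin{equation}\label{Key}
g^{cd}\pa_db=-\varphi X^c+s^{-1/2}\sfb .
\end{equation}
This is where the choice of $X$ matters.

Consider the polarized energy-momentum current
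$$
{\sf T}^c=g^{cd}(\pa_d\Theta\,\pa_a\Sigma+\pa_a\Theta\,\pa_d\Sigma)-\delta_a^c\,g^{de}\pa_d\Theta\,\pa_e\Sigma .
$$
It satisfies $\pa_c{\sf T}^c=\cP\Theta\,\pa_a\Sigma+\pa_a\Theta\,\cP\Sigma+O(|\pa h||\pa\Theta||\pa\Sigma|)$, and $|\pa h|\le s^{-1/2}$. Thus $\pa_c(b{\sf T}^c)$ and $b\,\pa_c{\sf T}^c$ are negligible, and so is $(\pa_cb){\sf T}^c$. By \eqref{Key}, this means that
$$
\varphi\,(X\Theta\,\pa_a\Sigma+\pa_a\Theta\,X\Sigma)+\pa_ab\,g^{de}\pa_d\Theta\,\pa_e\Sigma
$$
is negligible. Its last term is negligible by itself, since it equals
$$
\pa_d\bigl(\pa_ab\,g^{de}\Theta\,\pa_e\Sigma\bigr)-\pa_ab\,\Theta\,\cP\Sigma-\pa_d\bigl(\pa_ab\,g^{de}\bigr)\Theta\,\pa_e\Sigma .
$$
Finally,
$$
\varphi\,(\pa_a\Theta\,X\Sigma-X\Theta\,\pa_a\Sigma)=\varphi X^c\bigl(\pa_a(\Theta\,\pa_c\Sigma)-\pa_c(\Theta\,\pa_a\Sigma)\bigr)
$$
is a sum of divergences and of terms $\sfb\,\Theta\,\pa\Sigma$. Adding the two relations shows that $2\varphi\,\pa_a\Theta\,X\Sigma$ is negligible. This proves \eqref{Tri}.

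\smallskip
{\it Step 3: Energy Estimate.}
For $|I|\le N$, \eqref{En1} and Step 1 give
$$
e[Z^Iw^1](s)\lesssim\ve+\ve_1\int_3^s\cG_k\frac{ds'}{s'} .
$$
For $1\le j<J$ and $|I|\le N+j$, they give $e[Z^IU^1]\lesssim\ve+\ve_1s^{j/2}\cG_k$.

For $|I|=N+J$, let $y=\sup_{s'\le s}s'^{-J/2}\tilde e[Z^IU^1]$. By \eqref{En2}, \eqref{S1} and \eqref{Tri},
$$
y^2\le C\ve^2+\frac{C_0}Jy^2+C(\ve+\ve_1\cG_k)y+C\ve_1\cG_k^2 .
$$
Since $J\ge2C_0$, we get
\begin{equation}\label{Top}
e[Z^IU^1]\lesssim s^{J/2}\bigl(\ve+\ve_1^{1/2}\cG_k\bigr)\qquad(|I|\le N+J).
\end{equation}

For $|I|=N+J+1$, let $\phi=t^{-1}Z^Ih^1$. Then
$$
\cP\phi=t^{-1}(-2\Lambda Z^Iv+F_I')+O(t^{-1}|\pa\phi|)+O(t^{-3}|Z^Ih^1|),
$$
with absolute constants in the last two terms. Note that $t^{-1}=s^{-1}(s/t)$ and that $Z^I$ contains a translation. By \eqref{Top} and \eqref{S2}, all terms except $O(t^{-1}|\pa\phi|)$ have norm $O\bigl(s^{J/2-1}(\ve+\ve_1^{1/2}\cG_k)\bigr)$. Also, $\|t^{-1}\pa\phi\|\le s^{-1}e[\phi]$. Since $J$ is large, this term is absorbed in \eqref{En1} as above. Hence $e[\phi]$ also satisfies the bound \eqref{Top}.

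Altogether,
$$
\cE_k(s)\lesssim\ve+\ve_1^{1/2}\cG_k(s)+\ve_1\int_3^s\cG_k\frac{ds'}{s'} .
$$
For small $\ve_1$, Gronwall's lemma and induction on $k$ give $\cE_k\lesssim\ve s^{(2k+1)\delta}\le\ve s$, with a constant independent of $A$. By \eqref{H1}, \eqref{H2} and \eqref{Sob}, we conclude that
\begin{equation}\label{Poly}
|Z^IU|\lesssim\ve t^{1/2}\qquad(|I|\le N-4).
\end{equation}

\smallskip
{\it Step 4: Decay Estimates, Part 1.}
Apply Lemma~\ref{Interp} with $i=20$ and $n=N/8$ to $Z^Iw$, $\pa Z^Iw$ and $Z^Iv$ for $|I|\le N_1$. The hypotheses hold by \eqref{B} and \eqref{Poly}. The regions $t\le4$ and $u\le3/2$ are covered by our assumptions. With $\ve_2=CA^{1-\theta}\ve$, we find
\begin{equation}\label{L}
|Z^Iw|+u|\pa Z^Iw|\le\ve_2t^{-1+\sigma},\qquad|Z^Iv|\le\ve_2t^\sigma\rho\qquad(|I|\le N_1+20).
\end{equation}
So Lemma~\ref{Cons} holds with $(\ve_2,\sigma)$ in place of $(\ve_1,\delta)$. We shall use \eqref{L} only in terms which have a power of $t$ to spare.

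From now on, $n=N_1+6$. Let $|I|\le n$, with level $k$. We apply $Z^I$ to \eqref{Eqw}. By \eqref{Good}, \eqref{C1} and \eqref{C2}, $Z^I(H^{ab}\pa_a\pa_bw)$ is $O(\ve_2t^{-5/2+3\sigma}u^{-1})$. The same bound holds for the products of $\vv$ with a differentiated $w$. We treat $Q(\pa w,\pa w)$ by Lemma~\ref{Null}, \eqref{C1} and \eqref{C2}. The cubic terms and those containing $f$ are $O(\ve_2t^{-9/4}u^{-3/4})$. Thus
\begin{equation}\label{BoxW}
\Box Z^Iw=P_I\,\ell\otimes\ell+O\Bigl(\sum|Z^{I_1}v||Z^{I_2}v|\Bigr)+O(\ve_2t^{-9/4}u^{-3/4}).
\end{equation}
In the sum, $|I_1|,|I_2|\le|I|+2$, and the two levels add up to at most $k$. Moreover $|P_I|\lesssim\sum_{|I'|\le|I|}|\pa_tZ^{I'}w|_\cT^2$.

Let $\phi=Z^Iw$ and $r\ge t/2$. We have
$$
L(\pa_t-\pa_r)(r\phi)=-r\Box\phi+r^{-1}\Delta_{S^2}\phi .
$$
Modulo $\ell\otimes\ell$, the right-hand side is $O\bigl(\ve_2(t^{-2+2\sigma}+t^{-5/4}u^{-3/4})\bigr)$. Since $\ell$ is constant along $L$, we can integrate from $t=2u$, where \eqref{L} applies. Using $|rL\phi|+|\phi|\lesssim\ve_2t^{-1+\sigma}$, we get
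\begin{equation}\label{Trans}
|\pa_tZ^Iw|_\cT\lesssim\ve_2t^{-1}u^{-3/4}\qquad(|I|\le n).
\end{equation}
For $r\le t/2$ this is weaker than \eqref{L}. In particular, $|P_I|\lesssim\ve_2t^{-2}u^{-3/2}$.

\smallskip
{\it Step 5: Decay Estimates, Part 2.}
Let $\delta'=\delta/(2n)$. For $0\le k\le n/2-1$, define
$$
{\sf W}_k=\sup_{\cD_S}\sum_{|I|\le n-2}\frac{t^{1-k\delta'}|Z^Iw|}{\log(2t/u)},\qquad
{\sf V}_k=\sup_{\cD_S}\sum_{|I|\le n}\frac{|Z^Iv|}{t^{k\delta'}\rho},
$$
where the sums are over levels at most $k$. These are finite, since $\cD_S$ is compact. Apply Lemma~\ref{John} to $Z^Iw^1$, using \eqref{BoxW}, \eqref{Ext} and $t^{-3}\le t^{-9/4}u^{-3/4}$. This gives
\begin{equation}\label{Wk}
{\sf W}_k\lesssim\ve_2+\sum_{i=0}^k{\sf V}_i{\sf V}_{k-i}.
\end{equation}

To estimate ${\sf V}_k$, let $|I|\le n$, with level at most $k$, and put $\psi=\rho^{-1}Z^Iv$. Every term on the right of \eqref{Eqv} contains a factor $\vv$. Hence \eqref{L} gives $\cM Z^Iv=\Box Z^Iv+O(\ve_2t^{-1+2\sigma}\rho)$, and the same with one more translation. By \eqref{Ell},
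\begin{equation}\label{Near}
|Z^Iv|+|\pa Z^Iv|\lesssim\ve_2(u/t)\,t^{2\sigma}\rho .
\end{equation}
Thus $|\psi|\lesssim\ve_2$ where $u\le t^{9/10}$. On $u=t^{9/10}$ we also get $|\pa_s\psi|\lesssim\ve_2(s/t)t^{2\sigma}\lesssim\ve_2$.

Now let $u\ge t^{9/10}$, so that $t/s\le t^{1/20}$. On each ray from the origin, $\rho$ is a constant multiple of $s^{-3/2}$, and $s_a$ is constant. Let $\bar H=(\eta+w)^{-1}-\eta^{-1}$ and $\kappa=1-\bar H^{ab}s_as_b$. By \eqref{L},
$$
|\kappa-1|\lesssim\ve_2,\qquad|\pa_s\kappa|\lesssim\ve_2t^{-5/4}.
$$
In $Z^I$ applied to \eqref{Eqv}, every term which has two factors from $v$, a differentiated $w$, two factors from $w$, or a factor $f$ is $O(\ve_2t^{-3/2+2\sigma}\rho)$. The remaining commutators are $\Omega^\beta w\cdot\pa^2Z^{I'}v$, where $1\le|\beta|\le k$, $|I'|+2\le n$, and $I'$ has level at most $k-|\beta|$. Using \eqref{Ray} and the polar form of $\Box$, we obtain
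$$
|\kappa\,\pa_s^2\psi+\cM\psi|\lesssim\ve_2t^{-5/4}+t^{-1+k\delta'}\log(2t/u)\sum_{i=1}^k{\sf W}_i{\sf V}_{k-i}.
$$
We integrate $(\kappa|\pa_s\psi|^2+\cM\psi\cdot\psi)^{1/2}$ along the ray, starting from $u=t^{9/10}$ or from $t=3$. On a ray $ds=(s/t)dt$, and $(s/t)\log(2t/u)$ is bounded. Therefore
\begin{equation}\label{Vk}
{\sf V}_k\lesssim\ve_2+\sum_{i=1}^k{\sf W}_i{\sf V}_{k-i}.
\end{equation}

For $k=0$ the sum is empty, so ${\sf V}_0\lesssim\ve_2$, and then ${\sf W}_0\lesssim\ve_2$. If the lower levels are $O(\ve_2)$, then \eqref{Wk} and \eqref{Vk} give ${\sf W}_k+{\sf V}_k\lesssim\ve_2+\ve_2({\sf W}_k+{\sf V}_k)$. By induction,
\begin{equation}\label{WV}
{\sf W}_k+{\sf V}_k\lesssim\ve_2\qquad(0\le k\le n/2-1).
\end{equation}
In particular, $|Z^Iw|\lesssim\ve_2t^{-1+\delta/2}$ for $|I|\le N_1+4$, and $|w|\lesssim\ve_2t^{-1}\log t$.

\smallskip
{\it Step 6: Decay Estimates, the Final Part.}
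Let $\phi=Z^Iw$ with $|I|\le N_1$. By \eqref{BoxW}, \eqref{Trans} and \eqref{WV}, $|\Box\phi|\lesssim\ve_2t^{-2+\delta/2}u^{-1}$. Hence
$$
|\pa_s(s^3\pa_s\phi)|=|s\Delta_H\phi-s^3\Box\phi|\lesssim\ve_2s\,t^{-1+\delta/2}.
$$
Integrate along the ray from $u=1$ or $t=3$, where $s^3\pa_s\phi=O(\ve)$. We get $|\pa_s\phi|\lesssim\ve_2s^{-1}t^{-1+\delta/2}$, and \eqref{Ray} gives $u|\pa\phi|\lesssim\ve_2t^{-1+\delta/2}$.

Together with \eqref{Trans} and \eqref{WV}, this proves \eqref{B} with $\ve_1$ replaced by $CA^{1-\theta}\ve$, where $C$ is independent of $A$. Choosing $A_0$ with $CA_0^{-\theta}\le1/2$ completes the proof of Proposition~\ref{Boot}.

\smallskip
{\it Step 7: Conclusion.}
Take the solution of Lemma~\ref{Local}, with $v$ given by Lemma~\ref{Red}. For a fixed large $A$, \eqref{B} holds when $S$ is close to $3$. As long as it holds, the hyperboloids are uniformly spacelike and the derivatives of $g$ up to order $8$ are bounded. Proposition~\ref{Boot}, Lemma~\ref{Local} and continuity show that the solution exists and satisfies \eqref{B} for all $S$. In the region $u\le3/2$ it equals $g^e$, whose components satisfy $|h^e|\lesssim\ve/t$ and $|\pa h^e|+|\pa^2h^e|\lesssim\ve/t^2$.

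The bounds for $g-\eta$ and $\Ric$ in \eqref{Decay} follow at once. The bound for $\Riem$ follows from \eqref{Sharp} with $|\alpha|=1$, because the terms containing $\lambda_\alpha$ cancel in the linearized curvature tensor. Since $g$ is uniformly close to $\eta$, the slices of constant $t$ are Cauchy hypersurfaces.

Finally, consider a future inextendible causal geodesic. We parametrize it by $t$, write $'=d/dt$, and let $\dot t$ be the derivative of $t$ with respect to an affine parameter. The geodesic equation and \eqref{Sharp} give
$$
(\log\dot t\,)'\le C\ve t^{-1}+C\ve t^{-1+\delta}u^{-1}|u'|^2\,{\bf 1}_{\{u\ge1\}} .
$$
By causality, $|u'|\le3$ and $u'\ge-C\ve t^{-1+\delta}$. So $\tilde u=u+t^{2\delta}$ is increasing, and $|u'|\le3\tilde u'$. Where $u\ge1$, we have $t^{-1+\delta}u^{-1}\lesssim\tilde u^{-2+3\delta}$. The last term above therefore has integral $O(\ve)$. It follows that $\dot t\lesssim t^{C\ve}$, and the affine length $\int dt/\dot t$ is infinite. This completes the proof of Theorem~\ref{Main}.\hfill$\square$

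\end{document}
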